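\documentclass{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\slk}{\operatorname{sl}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\inte}{\operatorname{int}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{T:main}{Theorem \ref{thm:main}}
\newtheorem*{T:higher}{Theorem \ref{thm:higher}}
\newtheorem*{T:transport}{Theorem \ref{thm:transport}}

\theoremstyle{definition}
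\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{notation}[theorem]{Notation}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Classification of open toric domains]{Classification of open toric domains and pseudoholomorphic cylinders of small energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask how much of the moment region of a star-shaped toric domain is remembered by the symplectomorphism type of its interior. In dimension four we prove that all of it is: two such open domains are symplectomorphic exactly when their moment regions are equal or are mirror images in the diagonal. We assume neither genericity nor convexity, and we allow corners and flat pieces, so the result covers every smooth star-shaped, every convex and every concave toric domain. The proof confines pseudoholomorphic cylinders of small energy by slicing them with toric fibers, and uses these cylinders to carry actions, indices and linking numbers of Reeb orbits from one boundary to the other. We also show that in every dimension at least six the statement fails, already for smooth convex toric domains.
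\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This paper brings the contact toric geometry of hypersurfaces in $\C^2$ to bear on the symplectic classification of open domains. The underlying difficulty is an old one. A symplectomorphism between two open domains need not extend to their boundaries, so it is unclear which features of the boundary it has to respect.

There are two main results. We classify four-dimensional open star-shaped toric domains up to symplectomorphism, under a mild regularity assumption on the boundary. We then show that the same classification is false in all higher dimensions. The tool behind the first result is a statement about closed Reeb orbits on an arbitrary, not necessarily toric, hypersurface that is squeezed between two toric ones.

\subsection{Open toric domains}

Put $x_j=\pi|z_j|^2$ and $t=x_2/(x_1+x_2)$ on $\C^2\setminus\{0\}$. A \emph{profile} is a continuous function $h:[0,1]\to(0,\infty)$. It defines the open star-shaped toric domain
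\[
X_h=\{0\}\cup\{z\in\C^2\setminus\{0\}\mid (x_1+x_2)\,h(t)<1\}.
\]
The moment region of $X_h$ is bounded by the axes and the \emph{moment curve} $P_h(t)=(1-t,t)/h(t)$. Affine profiles give ellipsoids, convex profiles give convex moment regions, and concave profiles give concave toric domains. Exchanging $z_1$ and $z_2$ identifies $X_h$ with $X_{\bar h}$, where $\bar h(t)=h(1-t)$. The classification problem asks whether this is the only coincidence.

Floer, Hofer and Wysocki \cite{FHW} showed that it is the only one among ellipsoids and among polydisks. For general domains, Cieliebak, Floer, Hofer and Wysocki \cite{CFHW} proved that the interior determines the action spectrum of a nondegenerate contact type boundary. On the other hand, the examples of Eliashberg--Hofer \cite{EH} and Cieliebak \cite{Ci} show that it does not determine the boundary itself. The standard numerical invariants do not settle the toric case. For instance, concave toric domains with the same weights have the same ECH capacities \cite{CCFHR}.

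The closest earlier work is due to Hutchings. His zeta function \cite{Hzeta} recovers the two axis intercepts of a smooth star-shaped toric domain from its interior, and in the same paper he announces a classification of some open toric domains by barcodes of equivariant symplectic homology. The follow-up \cite{Hclass}, which we quote from memory and do not use, treats \emph{generic convex or concave} domains in $\R^4$. We remove both the genericity and the convexity assumptions.

We call a profile \emph{admissible} if its derivative has one-sided limits at interior points and $t(1-t)h'(t)\to0$ at both ends; see Definition~\ref{def:admissible}. Every piecewise $C^1$ profile is admissible, and so is every convex or concave profile.

\begin{T:main}
Let $h$ and $k$ be admissible profiles. Then $X_h$ and $X_k$ are symplectomorphic if and only if $k=h$ or $k=\bar h$.
\end{T:main}

In particular, two smooth star-shaped toric domains in $\C^2$ with symplectomorphic interiors have strictly contactomorphic boundaries. We make no claim for profiles that are merely continuous or merely Lipschitz. The restriction on the dimension cannot be dropped.

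\begin{T:higher}
For every $n\geq3$ there are two smooth convex toric domains in $\C^n$ that are mapped to each other by a Hamiltonian diffeomorphism of $\C^n$, although no permutation of the coordinates relates their moment regions.
\end{T:higher}

\subsection{Closed Reeb orbits seen from the interior}

A line with rational normal $v=(p,q)$ that is tangent to the moment curve corresponds to a torus of closed Reeb orbits. The line is determined by $v$ and the action of these orbits. The order of two such tori along the curve is recorded by a linking number. So the curve can be rebuilt if we can move actions, classes and linking numbers from one boundary to the other.

To do so we squeeze $X_h$ between two smooth toric domains $Y_-\subset Y_+$ that nearly touch along finitely many tori of closed orbits. We call these tori \emph{marks}. The conditions we need on them are listed in Setup~\ref{setup:marks}. Below, $\cA$ is the action, $CZ$ the Conley--Zehnder index and $\slk$ the self-linking number.

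\begin{T:transport}
Let $(\tau_i,v_i)$, $v_i=(p_i,q_i)$, be confined marks for $Y_-\subset Y_+$ with $\tau_1<\dots<\tau_m$. Let $Z$ be a star-shaped domain with nondegenerate boundary, all of whose closed Reeb orbits have action larger than $\max_iE_i$. Let $\psi:Z\to\inte Y_+$ be a symplectic embedding with $Y_-\subset\psi(\inte Z)$. Then $\partial Z$ carries simple closed Reeb orbits $\gamma_1,\dots,\gamma_m$ with
\[
A_i^-\leq\cA(\gamma_i)\leq A_i^+,\qquad CZ(\gamma_i)=2(p_i+q_i)+\kappa_i,\qquad \slk(\gamma_i)=p_iq_i-p_i-q_i,
\]
and $\lk(\gamma_i,\gamma_j)=p_iq_j$ whenever $i<j$ and $\gamma_i\neq\gamma_j$.
\end{T:transport}

The method comes from the work of Marinkovi\'c, Nelson, Rechtman, Starkston, Tanny and Wang \cite{MNRSTW} on algebraic torsion of contact toric $3$-manifolds. They exhibit one circle-invariant pseudoholomorphic curve and show that it persists, using Wendl's automatic transversality theorem. They then exclude competing curves by following the homology classes of their slices with the toric fibers, so that the shape of the moment curve acts as a barrier. We follow the same plan. Our barrier, Lemma~\ref{lem:barrier}, is measured by the depth of a bump in the moment curve instead of a rotation by $\pi$. It gives an energy threshold that depends on values of the profile and not on its curvature. This is what lets $Y_\pm$ approach a degenerate or non-smooth boundary.

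\begin{remark}
Several other ingredients have a history. Computing the area of a curve from its toric slices goes back to Hutchings and Sullivan \cite{HS}. Controlling linking numbers along cylinders by positivity of intersections is the mechanism of \cite{HMS}, and, for small energy, of the braid stability theorem of Alves and Meiwes \cite{AM}. The exclusion of multiple covers in \S\ref{sec:neck} is a special case of Hutchings' partition conditions \cite{Hlect}. The Hamiltonian used for Theorem~\ref{thm:higher} is of the kind that relates different product tori in the work of Chekanov \cite{Ch} and Brendel \cite{Br}.
\end{remark}

\subsection{Organization of the paper}

In \S\ref{sec:prelim} we describe toric domains and their Reeb dynamics in terms of profiles, and in \S\ref{sec:background} we state the results on pseudoholomorphic curves that we quote. In \S\ref{sec:classification} we prove Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:transport} and the existence of suitable domains $Y_\pm$. These domains are built in \S\ref{sec:test}. Theorem~\ref{thm:transport} is proved in \S\ref{sec:barrier}, \S\ref{sec:construct} and \S\ref{sec:neck}. The higher-dimensional examples are in \S\ref{sec:higher}.

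\section{Preliminaries on toric domains and their Reeb dynamics}\label{sec:prelim}

We use the angles $\theta_j=\frac1{2\pi}\arg z_j$, so that the standard Liouville form is $\lambda_0=x_1d\theta_1+x_2d\theta_2$ and $\omega_0=d\lambda_0$. Note that a larger profile gives a smaller domain.

\begin{notation}
A vector $w\in\R^2$ determines the affine function $\ell_w(t)=(1-t)w_1+tw_2$, so that $w\cdot P_h(t)=\ell_w(t)/h(t)$. We write $\bar w=(w_2,w_1)$.
\end{notation}

\subsection{Admissible profiles and their tangent lines}

\begin{definition}\label{def:admissible}
A profile $h$ is \emph{admissible} if it is locally Lipschitz on $(0,1)$ and its almost everywhere defined derivative satisfies the following.
\begin{enumerate}
\item The one-sided limits $h'(t-)$ and $h'(t+)$ exist at each $t\in(0,1)$.
\item $t(1-t)h'(t)\to0$ as $t\to0$ and as $t\to1$.
\end{enumerate}
\end{definition}

A convex profile is admissible because $h(t)-h(0)\leq th'(t)\leq h(2t)-h(t)$, and similarly at $t=1$. The concave case is the same with the inequalities reversed.

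Let $h$ be admissible, and let $\partial h(t)$ be the closed interval with endpoints $h'(t\pm)$. We call $t$ a \emph{corner} if this interval is not a point. There are at most countably many corners, and $h$ is differentiable elsewhere. Define
\[
\cT(h)=\{(t,L)\mid t\in[0,1],\ L\text{ affine},\ L(t)=h(t),\text{ and }L'\in\partial h(t)\text{ if }0<t<1\}.
\]
By condition (1) this is a closed set. Let $B(h)$ be the set of $t\in(0,1)$ near which $h$ is not affine, and let $\cT^*(h)$ consist of the pairs in $\cT(h)$ with $t\in B(h)$.

\begin{definition}
A \emph{lower window} of $h$ consists of a compact interval $I\subset(0,1)$ and a nonempty open interval $S\subset\R$ with the following property. For each $\sigma\in S$, the line $L_\sigma$ of slope $\sigma$ that touches $h|_I$ from below is positive on $I$ and touches only at interior points of $I$. An \emph{upper window} is defined in the same way with lines touching from above. The pairs $(t,L_\sigma)$ with $t\in I$ and $L_\sigma(t)=h(t)$ are the \emph{contact pairs} of the window.
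\end{definition}

Write $L_\sigma(t)=\sigma t-h^*(\sigma)$. The Legendre transform $h^*$ is convex for a lower window and concave for an upper one. So for all but countably many $\sigma$ there is a single contact point $t(\sigma)$, and
\begin{equation}\label{eq:legendre}
t(\sigma)=\frac{dh^*}{d\sigma},\qquad (t(\sigma),L_\sigma)\in\cT^*(h).
\end{equation}
Two lines of one window are never proportional, since they are positive on $I$ and touch $h$ from the same side. Hence the direction of the vector $(L_\sigma(0),L_\sigma(1))$ depends continuously and injectively on $\sigma$.

\begin{lemma}\label{lem:windows}
Let $t\in B(h)$.
\begin{enumerate}[label=(\alph*)]
\item Suppose $t$ is not a corner. Every interval $I$ around $t$ that is short enough belongs to a window, and its contact pairs converge to the unique element of $\cT(h)$ over $t$ as $I$ shrinks.
\item Suppose $t$ is a corner and $\bar S\subset\inte\partial h(t)$. Then $(I,S)$ is a window for every short interval $I$ around $t$, and $t$ is its only contact point.
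\end{enumerate}
\end{lemma}

\begin{proof}
In (a), $h$ is not affine on $I$, so it passes strictly below or strictly above its chord. Take for $S$ a small neighborhood of the slope of the chord. The slopes of the resulting lines tend to $h'(t)$ as $I$ shrinks. In (b), for $\sigma\in S$ the function $h'-\sigma$ has a fixed sign on each side of $t$ in $I$, and the two signs are opposite. In both cases the slopes are bounded, so the lines are positive on a short interval.
\end{proof}

\subsection{Reeb orbits of smooth profiles}

A \emph{star-shaped domain} is a compact $Y\subset\C^2$ whose boundary is smooth and transverse to the radial vector field. We give $\partial Y$ the contact form $\lambda_Y=\lambda_0|_{\partial Y}$. Radial projection identifies its kernel with the standard contact structure $\xi$ on $S^3$, which is trivialized by $\mathbf s=(-\bar z_2,\bar z_1)$. All indices, writhes and self-linking numbers refer to $\mathbf s$.

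For a smooth profile $g$, the closure $Y_g$ of $X_g$ is a star-shaped domain. Let $T_t\subset\partial Y_g$ be the toric fiber over $P_g(t)$. The contact form is $P_g(t)\cdot d\theta$ and the Reeb field is $N_g(t)\cdot\partial_\theta$, where
\[
N_g=(g-tg',\ g+(1-t)g').
\]
Thus $\ell_{N_g(t)}$ is the tangent line to the graph of $g$ at $t$. For $0<t<1$ and a primitive $v\in\Z^2$, the torus $T_t$ is filled by simple orbits of class $v$ and action $A$ exactly when $N_g(t)=v/A$. The remaining simple orbits are the two \emph{axis orbits} $T_0$ and $T_1$, of actions $1/g(0)$ and $1/g(1)$.

We call $g$ \emph{generic} if $N_g(0)$ and $N_g(1)$ have irrational directions, and $g''(t)\neq0$ whenever $N_g(t)$ has a rational direction. Since $\det(N_g,N_g')=gg''$, the contact form of a generic profile is Morse--Bott, with nondegenerate axis orbits.

\begin{lemma}\label{lem:generic}
Let $g$ be a smooth profile and let $F\subset(0,1)$ be a finite set on which $g''\neq0$. There are generic profiles arbitrarily $C^\infty$-close to $g$ that agree with $g$ on a fixed neighborhood of $F$.
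\end{lemma}

\begin{proof}
Let $\chi$ vanish near $F$ and equal $1$ outside a compact neighborhood of $F$ on which $g''\neq0$. For small $w$, the second derivative of $g+\chi\ell_w$ vanishes exactly on $D=\{g''=0\}$, and on $D\cup\{0,1\}$ the vector $N_g$ is replaced by $N_g+w$. For each $v\in\Z^2\setminus\{0\}$, the points of $D$ are critical for $\det(v,N_g)$. By Sard's theorem, almost every $w$ has $\det(v,N_g+w)\neq0$ on $D\cup\{0,1\}$ for all such $v$.
\end{proof}

\begin{lemma}\label{lem:indices}
Let $g$ be generic and let $\gamma\subset T_t$, $0<t<1$, be a simple orbit of class $(p,q)$. Its self-linking number and Robbin--Salamon index are
\[
\slk(\gamma)=pq-p-q,\qquad RS(\gamma)=2(p+q)+\tfrac12\sgn g''(t).
\]
If $\gamma'\subset T_{t'}$ has class $(p',q')$ and $t<t'<1$, then $\lk(\gamma,\gamma')=pq'$. The axis orbits have $\slk=-1$.
\end{lemma}

\begin{proof}
In the solid tori on the two sides of a separating fiber, $\gamma$ is homologous to $pT_0$ and $\gamma'$ to $q'T_1$. This gives the linking number. The section $e^{2\pi i(\theta_1+\theta_2)}\mathbf s$ of $\xi$ is torus-invariant and transverse to the fibers. The push-off of $\gamma$ along it links $\gamma$ exactly $pq$ times. In this trivialization the linearized flow is a shear with $RS=\frac12\sgn g''(t)$; see \cite[\S8.3]{MNRSTW}. The section turns $p+q$ times relative to $\mathbf s$ along $\gamma$, which gives both formulas. The axis orbits project to Hopf circles.
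\end{proof}

We will use the following standard perturbation \cite[Lemmas 2.3 and 2.4]{Bo}, described for toric forms in \cite[\S8.2]{MNRSTW}.

\begin{lemma}\label{lem:perturb}
Let $g$ be generic and $\Lambda>0$. There are star-shaped domains $Z$ with nondegenerate boundary, arbitrarily $C^\infty$-close to $Y_g$, such that every orbit of action at most $\Lambda$ is close to an orbit on $\partial Y_g$ with the same covering multiplicity. A simple orbit close to a Morse--Bott orbit $\gamma$ has index $RS(\gamma)\pm\frac12$.
\end{lemma}

\subsection{Smooth approximation from the inside}

\begin{lemma}\label{lem:approx}
Let $k$ be admissible. There are $a>0$ and generic smooth profiles $g_n>k$, converging uniformly to $k$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item Every closed orbit on $\partial Y_{g_n}$ has action at least $a$.
\item If $s_n\to s$ and the tangent lines of $g_n$ at $s_n$ converge to $L$, then $(s,L)\in\cT(k)$.
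\end{enumerate}
\end{lemma}

\begin{proof}
Extend $k|_{[1/n,1-1/n]}$ to $\R$ by constants and convolve with a mollifier supported in $[-\frac1{2n},\frac1{2n}]$. Add constants tending to zero to make the result larger than $k$, and apply Lemma~\ref{lem:generic}. For $s\in(0,1)$, the slope $g_n'(s_n)$ is, up to $o(1)$, an average of values of $k'$ near $s$. This proves (b).

For $t\leq\frac14$ we have $t|g_n'(t)|\leq2\sup_{t'\leq2t}t'|k'(t')|+o(1)$. By condition (2) of Definition~\ref{def:admissible} there are $t_0,C>0$ such that, for large $n$, the first component of $N_{g_n}$ lies in $(0,C]$ on $[0,t_0]$. An orbit of action $A$ in this region has $A\cdot(N_{g_n})_1\in\Z_{>0}$, so $A\geq1/C$. The same holds near $t=1$ with the second component. On $[t_0,1-t_0]$ the vectors $N_{g_n}$ are uniformly bounded, and $A\geq1/|N_{g_n}|$. Discarding finitely many $n$ gives (a).
\end{proof}

\section{Background on pseudoholomorphic cylinders}\label{sec:background}

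The map $(r,y)\mapsto e^{r/2}y$ identifies the symplectization $\R\times\partial Y$ of a star-shaped domain with $\C^2\setminus\{0\}$. An almost complex structure on it is \emph{$\lambda_Y$-compatible} if it is $\R$-invariant, sends $\partial_r$ to the Reeb field, and restricts to a $d\lambda_Y$-compatible structure on $\xi$.

By a \emph{cobordism} we mean $W=Y\setminus\psi(\inte Y')$, where $Y,Y'$ are star-shaped domains with Morse--Bott or nondegenerate boundaries and $\psi:Y'\to\inte Y$ is a symplectic embedding. Since $Y'$ is contractible, $\omega_0|_W$ has a primitive restricting to $\lambda_Y$ and $\lambda_{Y'}$, and $W$ has the homology of $S^3\times[0,1]$. On the completion $\widehat W$ we use almost complex structures that are $\omega_0$-compatible on $W$ and compatible with the contact forms on the two ends.

All curves are asymptotic to closed Reeb orbits at their punctures. The \emph{energy} $E(u)$ of a curve is the total action of its positive ends minus that of its negative ends. By Stokes' theorem $E(u)\geq0$, and every nonconstant curve has a positive end. In a symplectization, $u^*d\lambda_Y$ is pointwise nonnegative with integral $E(u)$, and a cylinder of zero energy is a trivial cylinder over an orbit.

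\subsection{Index and transversality}

An end on a Morse--Bott torus is called \emph{fixed} if its asymptotic orbit is prescribed, and \emph{free} if it may move in the torus. Give such an end the index $\mu=RS+\frac12$ if it is positive and free, or negative and fixed. Give it $\mu=RS-\frac12$ in the other two cases. At a nondegenerate orbit put $\mu=CZ$. Relative first Chern numbers vanish in our trivialization, because $c_1(\C^2)=0$ and $H^1(S^3)=0$. So a cylinder has Fredholm index
\[
\ind(u)=\mu(\text{positive end})-\mu(\text{negative end}),
\]
see \cite[(1.1) and \S3.2]{We}. We quote three facts.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} An immersed cylinder of index $0$ for which $\mu$ is odd at both ends is regular, for every $J$. It therefore persists under small changes of $J$ on $W$. This is the case $c_N=-1$, $Z(du)=0$ of \cite[Theorem 1]{We}.
\item\label{T2} If $J$ is generic in the interior of $W$, a somewhere injective cylinder with one positive and one negative end in $\widehat W$ has $\ind\geq0$; see \cite{Bo,Dr}.
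\item\label{T3} In the symplectization of a nondegenerate contact $3$-manifold with generic $J$, every nontrivial cylinder with one positive and one negative end has $\ind\geq1$, even if it is multiply covered \cite[Lemma 2.5(a)]{HN}.
\end{enumerate}

\subsection{Adjunction and writhe}

Let $u$ be a somewhere injective cylinder in $\widehat W$ from $\gamma_+^{m_+}$ to $\gamma_-^{m_-}$, where $\gamma_\pm$ are simple. We allow Morse--Bott ends only when they are simply covered. Far out, the ends of $u$ trace braids around $\gamma_\pm$ whose writhes $w_\pm$ are well defined \cite{Si}, and $w_\pm=0$ if $m_\pm=1$. Since $W$ has the homology of $S^3\times[0,1]$, the relative adjunction formula \cite[\S3.3]{Hlect} reads
\begin{equation}\label{eq:adjunction}
\big(m_+^2\slk(\gamma_+)+w_+\big)-\big(m_-^2\slk(\gamma_-)+w_-\big)=2\delta(u).
\end{equation}
Here $\delta(u)\geq0$, with equality exactly when $u$ is embedded. At nondegenerate ends we have the writhe bounds \cite[\S5.1]{Hlect}, \cite[\S3.1]{HN}
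\begin{equation}\label{eq:writhe}
w_+\leq(m_+-1)\left\lfloor CZ(\gamma_+^{m_+})/2\right\rfloor,\qquad w_-\geq(m_--1)\left\lceil CZ(\gamma_-^{m_-})/2\right\rceil.
\end{equation}
Finally, let $u,u'$ be cylinders with simple ends $\gamma_\pm$ and $\gamma'_\pm$, where $\gamma_+\neq\gamma_+'$ and $\gamma_-\neq\gamma'_-$. Positivity of intersections gives
\begin{equation}\label{eq:linking}
\lk(\gamma_+,\gamma_+')-\lk(\gamma_-,\gamma_-')=u\cdot u'\geq0.
\end{equation}

\subsection{Compactness}

Let $u_n$ be $J_n$-holomorphic cylinders in $\widehat W$ whose ends lie on given Morse--Bott tori. Suppose that $J_n$ is independent of $n$ on the ends, and that $J_n$ either converges or stretches the neck along a nondegenerate contact type hypersurface. By the compactness theorem \cite[\S10]{BEHWZ}, see also \cite[Lecture 9]{Wlect}, a subsequence converges to a holomorphic building of genus zero. The building has one positive and one negative end, at the limits of the asymptotic orbits of the $u_n$. Consecutive levels match along closed orbits, and the energies of the components add up to $E(u_n)$.

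\begin{lemma}\label{lem:chain}
Suppose $E(u_n)$ is smaller than the action of every closed orbit on $\partial W$ and on the stretching hypersurface. Then each level of the limit is a single cylinder with one positive and one negative end.
\end{lemma}

\begin{proof}
The components form a tree and every nonconstant component has a positive end. Since the building has only one positive end, each component has exactly one and there are no nodes. If some component had two negative ends, one of the branches below it would end in a plane. The energy of that plane is the action of a closed orbit, which exceeds the total energy.
\end{proof}

\section{Classification of four-dimensional open toric domains}\label{sec:classification}

In this section we prove the following theorem. The two inputs that need more work, Proposition~\ref{prop:test} and Theorem~\ref{thm:transport}, are stated here and proved in later sections.

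\begin{theorem}\label{thm:main}
Let $h$ and $k$ be admissible profiles. Then $X_h$ and $X_k$ are symplectomorphic if and only if $k=h$ or $k=\bar h$.
\end{theorem}

\begin{setup}\label{setup:marks}
Let $g_+<g_-$ be generic smooth profiles and $Y_\pm=Y_{g_\pm}$, so that $Y_-\subset\inte Y_+$. A \emph{mark} is a pair $(\tau,v)$, with $\tau\in(0,1)$ and $v\in\Z^2$ primitive, such that $N_{g_\pm}(\tau)=v/A^\pm$ for some $A^\pm>0$, and $g_+''(\tau)$ and $g_-''(\tau)$ have the same sign $\kappa\in\{\pm1\}$. Its \emph{energy} is $E=A^+-A^->0$. The mark is \emph{confined} if for each $g\in\{g_+,g_-\}$ there is a compact interval $U\subset(0,1)$, with $\tau\in\inte U$, such that:
\begin{enumerate}
\item\label{c:period} every closed orbit on $\partial Y_g$ has action larger than $E$;
\item\label{c:unique} $\tau$ is the only point of $U$ at which $N_g$ is a positive multiple of $v$;
\item\label{c:axes} both components of $P_g$ are larger than $E$ on $U$;
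\item\label{c:depth} $|v\cdot P_g(b)-v\cdot P_g(\tau)|>E$ at both endpoints $b$ of $U$.
\end{enumerate}
For several marks we write $A_i^\pm$, $\kappa_i$ and $E_i$.
\end{setup}

\begin{setup}\label{setup:lines}
Let $h$ be admissible, and fix one window of $h$, or two windows with disjoint intervals. Let $L_1,\dots,L_m$ be distinct lines of these windows of the form $L_i=\ell_{v_i}/A_i$, with $v_i\in\Z^2$ primitive and $A_i>0$. We list the left window first. Within a lower window we list the lines by increasing slope, and within an upper window by decreasing slope.
\end{setup}

\begin{proposition}\label{prop:test}
In Setup~\ref{setup:lines}, for each small $\eps>0$ there are generic smooth profiles $g_+<h<g_-$ with confined marks $(\tau_i,v_i)$, where $\tau_1<\dots<\tau_m$ and $A_i^\pm\to A_i$ as $\eps\to0$.
\end{proposition}

\begin{theorem}\label{thm:transport}
Let $(\tau_i,v_i)$, $v_i=(p_i,q_i)$, be confined marks for $Y_-\subset Y_+$ with $\tau_1<\dots<\tau_m$. Let $Z$ be a star-shaped domain with nondegenerate boundary, all of whose closed Reeb orbits have action larger than $\max_iE_i$. Let $\psi:Z\to\inte Y_+$ be a symplectic embedding with $Y_-\subset\psi(\inte Z)$. Then $\partial Z$ carries simple closed Reeb orbits $\gamma_1,\dots,\gamma_m$ with
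\[
A_i^-\leq\cA(\gamma_i)\leq A_i^+,\qquad CZ(\gamma_i)=2(p_i+q_i)+\kappa_i,\qquad \slk(\gamma_i)=p_iq_i-p_i-q_i,
\]
and $\lk(\gamma_i,\gamma_j)=p_iq_j$ whenever $i<j$ and $\gamma_i\neq\gamma_j$.
\end{theorem}

\subsection{Recognizing the class of an orbit}

The self-linking number gives $(p-1)(q-1)$, and the index gives $p+q$ up to an error of one. For a dense set of directions this is enough.

\begin{definition}
A primitive $v=(p,q)$ is \emph{rigid} if $p\neq q$, if $p,q\notin\{0,1\}$, and if $v$ and $\bar v$ are the only integer solutions $(p',q')$ of
\begin{equation}\label{eq:rigid}
(p'-1)(q'-1)=(p-1)(q-1),\qquad |(p'+q')-(p+q)|\leq1.
\end{equation}
\end{definition}

\begin{lemma}\label{lem:rigid}
The directions of rigid vectors are dense in the circle.
\end{lemma}

\begin{proof}
Put $\Sigma=p+q$ and $D=|p-q|$. The directions for which $\rho=\Sigma/D$ is finite and not an integer are dense. Take primitive vectors with $|v|\to\infty$ whose directions converge to one of these. Eventually $p\neq q$, and $|p|,|q|\geq2$ because $\rho\neq\pm1$. Let $(p',q')$ solve \eqref{eq:rigid}, with $p'+q'=\Sigma+e$ and $D'=|p'-q'|$. From $4(p-1)(q-1)=(\Sigma-2)^2-D^2$ we get
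\[
D'^2-D^2=2e(\Sigma-2)+e^2.
\]
If $e=0$ then $(p',q')\in\{v,\bar v\}$. If the same $e=\pm1$ occurred along a subsequence, then $D'/D\to1$ and the integers $D'-D$ would converge to $e\rho\notin\Z$. So all but finitely many of the vectors are rigid.
\end{proof}

\subsection{Moving tangent lines from one profile to the other}

For the rest of this section, $\varphi:X_h\to X_k$ is a symplectomorphism and $h,k$ are admissible.

\begin{proposition}\label{prop:finite}
In Setup~\ref{setup:lines}, assume that the $v_i$ are rigid and that for $i\neq j$ the vector $v_i$ is parallel to neither $v_j$ nor $\bar v_j$. Then there are $k'\in\{k,\bar k\}$ and $s_1\leq\dots\leq s_m$ with $(s_i,L_i)\in\cT(k')$ for all $i$.
\end{proposition}

\begin{proof}
Take $a$ and $g_n$ from Lemma~\ref{lem:approx}, and take $Y_\pm$ from Proposition~\ref{prop:test}, with $\eps$ so small that all $E_i<a/2$. The set $\varphi(Y_-)$ is compact in $X_k$, so it lies in $\inte Y_{g_n}$ for large $n$. Let $Z\subset X_k$ be a small perturbation of $Y_{g_n}$ as in Lemma~\ref{lem:perturb}, with $\Lambda>a+\max_i A_i^+$. Theorem~\ref{thm:transport} applies to $\psi=\varphi^{-1}|_Z$ and gives orbits $\gamma_i$.

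We have $\slk(\gamma_i)=(p_i-1)(q_i-1)-1\neq-1$, so $\gamma_i$ is not close to an axis orbit. It is therefore close to a simple orbit of some class $v_i'=(p_i',q_i')$ in a torus $T_{s_i}\subset\partial Y_{g_n}$. Its index is odd, so it equals $2(p_i'+q_i')\pm1$ by Lemmas~\ref{lem:indices} and~\ref{lem:perturb}. Thus $v_i'$ solves \eqref{eq:rigid}, and $v_i'\in\{v_i,\bar v_i\}$. In particular the $v_i'$ are pairwise non-parallel, so the $s_i$ and the $\gamma_i$ are distinct.

For $i<j$, Lemma~\ref{lem:indices} gives the following values of $\lk(\gamma_i,\gamma_j)$.
\[
\begin{array}{c|cccc}
(v_i',v_j') & (v_i,v_j) & (\bar v_i,\bar v_j) & (v_i,\bar v_j) & (\bar v_i,v_j)\\ \hline
s_i<s_j & p_iq_j & q_ip_j & p_ip_j & q_iq_j\\
s_i>s_j & q_ip_j & p_iq_j & q_iq_j & p_ip_j
\end{array}
\]
The actual value is $p_iq_j$. This differs from $q_ip_j$ because $v_i$ and $v_j$ are not parallel, and from $p_ip_j$ and $q_iq_j$ because both vectors are rigid. So either $v_i'=v_i$ for all $i$ and the $s_i$ increase, or $v_i'=\bar v_i$ for all $i$ and the $s_i$ decrease. Replacing $g_n$ by $\bar g_n$ turns the second case into the first.

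In the first case, the tangent line of $g_n$ at $s_i$ is $\ell_{v_i}/A_i'$, where $A_i'$ is as close as we like to $[A_i^-,A_i^+]$. Let $\eps\to0$ and $n\to\infty$ along a subsequence on which the same case occurs and the $s_i$ converge. The tangent lines converge to $L_i$, and Lemma~\ref{lem:approx}(b) finishes the proof.
\end{proof}

So far the lines are tangent to $k'$ at unknown points. Monotonicity is what identifies these points.

\begin{proposition}\label{prop:ae}
Fix one window of $h$, or two windows with disjoint intervals. There is $k'\in\{k,\bar k\}$ such that, in each of these windows, $(t(\sigma),L_\sigma)\in\cT(k')$ for almost every $\sigma$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:rigid} we can choose inductively a sequence of lines of the windows, with slopes dense in each window, such that every finite subfamily satisfies the hypotheses of Proposition~\ref{prop:finite}. Apply that proposition to the first $m$ lines. The same $k'$ occurs for infinitely many $m$. A diagonal argument gives, for each window $(I,S)$, a monotone function $s$ on a dense subset of $S$ with $(s(\sigma),L_\sigma)\in\cT(k')$. Extend $s$ to $S$ by taking limits from the right. Since $\cT(k')$ is closed, this relation holds for all $\sigma\in S$. In particular
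\begin{equation}\label{eq:envelope}
k'(s(\sigma))=\sigma s(\sigma)-h^*(\sigma).
\end{equation}

Let $C$ be the countable set consisting of $0$, $1$ and the corners of $k'$. Since $s$ is monotone, it is locally constant at all but countably many points of $s^{-1}(C)$. If $s(\sigma)\notin C$, then $k'$ is differentiable at $s(\sigma)$ with slope $\sigma$. Moreover, $s$ is differentiable almost everywhere by Lebesgue's theorem. Hence the left side of \eqref{eq:envelope} has derivative $\sigma\,ds/d\sigma$ for almost every $\sigma$. By \eqref{eq:legendre}, the right side has derivative $\sigma\,ds/d\sigma+s(\sigma)-t(\sigma)$. Therefore $s(\sigma)=t(\sigma)$ almost everywhere.
\end{proof}

\subsection{Recovering the profile}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Only one implication needs an argument. Let $\varphi:X_h\to X_k$ be a symplectomorphism.

\medskip
\noindent\textbf{Step 1.} \emph{Either $\cT^*(h)\subset\cT(k)$ or $\cT^*(h)\subset\cT(\bar k)$.}

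Otherwise there are pairs $(t,L)$ and $(\hat t,\hat L)$ in $\cT^*(h)$ with neighborhoods $V$ and $\hat V$ that miss $\cT(k)$ and $\cT(\bar k)$ respectively. If $t\neq\hat t$, Lemma~\ref{lem:windows} gives two windows with disjoint intervals whose contact pairs lie in $V$ and in $\hat V$. If $t=\hat t$ is not a corner, then $L=\hat L$, and there is one window with all contact pairs in $V\cap\hat V$. If $t=\hat t$ is a corner, take a window whose $S$ fills almost all of $\partial h(t)$. It has an open set of slopes with contact pairs in $V$, and another with contact pairs in $\hat V$. Each case contradicts Proposition~\ref{prop:ae}.

After reflecting $k$ if necessary, we assume that $\cT^*(h)\subset\cT(k)$.

\medskip
\noindent\textbf{Step 2.} \emph{We have $\cT^*(h)=\cT^*(k)$.}

Let $t\in B(h)$. By Lemma~\ref{lem:windows} and \eqref{eq:legendre}, infinitely many slopes occur in $\cT^*(h)$ over every neighborhood of $t$. They also occur in $\cT(k)$, so $k$ is not affine near $t$. This shows $\cT^*(h)\subset\cT^*(k)$. The same reasoning for $\varphi^{-1}$ shows that $\cT^*(k)$ is contained in $\cT^*(h)$ or in $\cT^*(\bar h)$. In the first case we are done. In the second, $\cT^*(h)\subset\cT^*(k)\subset\cT^*(\bar h)$. Reflection is an involution that exchanges the two outer sets, so they are equal.

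\medskip
\noindent\textbf{Step 3.} \emph{The affine pieces.}

By Step 2, $B(h)=B(k)=:B$, and $h=k$ and $\partial h=\partial k$ on $B$. If $B$ is empty, both domains are ellipsoids. The Gromov width \cite{Gr} and the volume then determine the two axes up to order.

Otherwise let $t_0=\inf B$ and $t_1=\sup B$. Both profiles are affine on each gap of $B$, so they agree on $[t_0,t_1]$. Suppose $0<t_0<t_1$. The right derivatives of $h$ and $k$ agree at $t_0$, and $\partial h(t_0)=\partial k(t_0)$, so the left derivatives agree too. Hence $h=k$ on $[0,t_0]$. The same argument applies to $[t_1,1]$.

Finally, if $t_0=t_1$, each of $h$ and $k$ is the maximum or the minimum of the same two affine functions. The two choices give different volumes, so $h=k$.
\end{proof}

\section{Constructions of toric domains with confined marks}\label{sec:test}

In this section we prove Proposition~\ref{prop:test}. The profiles $g_\pm$ have to be close to $h$ only at the contact points, and this leaves room to give them a simple shape. We use a regularized maximum of finitely many smooth functions. It is smooth, lies above the maximum and arbitrarily close to it, and preserves convexity and bounds on first derivatives. It equals the largest function wherever that one exceeds the others by a prescribed small margin.

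\begin{proof}[Proof of Proposition~\ref{prop:test}]
In Steps 1--3 we treat a lower window $(I,S)$, and denote the given lines in it by $L_1,\dots,L_m$.

\medskip
\noindent\textbf{Step 1.} \emph{A convex model with separated tangency points.}

Add two lines $L_0$ and $L_{m+1}$ of the window, with smaller and larger slope than all the others. Write them as $\ell_{v_j}/A_j$ too, now with $v_j\in\R^2$. Choose contact points $t_j\in\inte I$, which need not be distinct, and set $y_j=P_h(t_j)$. Then $v_j\cdot y_i\leq A_j$, with equality for $i=j$. For small $\eta>0$ put
\[
y_i^\eta=y_i+\eta\frac{v_i}{|v_i|},\qquad A_j^\eta=A_j+\eta|v_j|,\qquad L_j^\eta=\frac{\ell_{v_j}}{A_j^\eta},
\]
and let $\tau_i$ be the $t$-coordinate of $y_i^\eta$. The $v_j$ have distinct directions. By the Cauchy--Schwarz inequality, $v_j\cdot y_i^\eta<A_j^\eta$ for $j\neq i$, while $v_i\cdot y_i^\eta=A_i^\eta$. In other words,
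\[
L_i^\eta(\tau_i)>L_j^\eta(\tau_i)\qquad\text{for }j\neq i.
\]
Since the slopes increase, $\tau_0<\dots<\tau_{m+1}$.

Let $c$ be a regularized maximum on $I$ of the parabolas $L_j^\eta(t)+\nu(t-\tau_j)^2$, where $\nu>0$ and the margin are very small compared with $\eta$. Then $c$ is convex, $c''(\tau_i)>0$, and the tangent line of $c$ at $\tau_i$ is $L_i^\eta$. As $\eta\to0$ we have $\tau_i\to t_i$, the function $c$ converges uniformly to $\max_jL_j\leq h$, and $c'$ stays bounded. From now on $\eta$ is taken very small compared with $\eps$.

\medskip
\noindent\textbf{Step 2.} \emph{The outer profile.}

On $I$ put $g_+=e^{-\eps}c$, so that $g_+<h$. Fix a compact interval $U\subset\inte I$ containing all $t_j$ in its interior. At the left endpoint of $U$ we have $L_0>L_i$ for $1\leq i\leq m$, and at the right endpoint $L_{m+1}>L_i$. Now $v_i\cdot P_{g_+}=A_iL_i/g_+$. So its value at $\tau_i$ tends to $A_i$ as $\eps\to0$, while its values on $\partial U$ stay below $A_i$ by a fixed amount.

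\medskip
\noindent\textbf{Step 3.} \emph{The inner profile.}

Fix $K$ larger than the Lipschitz constant of $h|_I$ and than all $|L_j'|$. Fix $\rho>0$ so small that the intervals $[t_*-2\rho,t_*+2\rho]$, for the distinct values $t_*$ among $t_1,\dots,t_m$, are disjoint and contained in $I$. On such an interval let $g_-$ be a regularized maximum of
\[
e^{\eps}c(t),\qquad h(t_*)+K(t-t_*),\qquad h(t_*)-K(t-t_*).
\]
The first function exceeds $h$ at $t_*$, and one of the other two exceeds $h$ at every other point. So $g_->h$. The function $g_-$ is convex, and it equals $e^\eps c$ near each $\tau_i$ with $t_i=t_*$. For these marks take $U=[t_*-\rho,t_*+\rho]$. On $\partial U$ we have $g_-\geq h(t_*)+K\rho>L_i$, so again $v_i\cdot P_{g_-}$ stays below $A_i$ there by a fixed amount.

\medskip
\noindent\textbf{Step 4.} \emph{Upper windows, and extension to $[0,1]$.}

For an upper window we reverse all inequalities, replace $\eta$ and $\nu$ by $-\eta$ and $-\nu$, and use regularized minima. The roles of the two profiles are exchanged. Thus $g_-=e^\eps c$ on $I$, and near $t_*$ the profile $g_+$ is a regularized minimum of $e^{-\eps}c$ and the two steep lines. We take $\rho$ small enough to keep $g_+$ positive.

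Each of $g_\pm$ is now defined on a disjoint union of intervals that contain the relevant sets $U$ in their interiors. Using cutoff functions that are independent of $\eps$ and equal to $1$ on these sets $U$, interpolate from $g_+$ to the constant $\frac12\min h$, and from $g_-$ to the constant $2\max h$. This gives smooth profiles $g_+<h<g_-$ on $[0,1]$ whose $C^1$ norms are bounded independently of $\eps$.

\medskip
\noindent\textbf{Step 5.} \emph{Checking confinement.}

Each $(\tau_i,v_i)$ has $A_i^\pm=e^{\pm\eps}A_i^\eta\to A_i$, so $E_i\to0$. The $C^1$ bound gives a positive lower bound, independent of $\eps$, for the actions of closed orbits and for the components of $P_{g_\pm}$ on $U$. Together with Steps 2 and 3, this gives conditions (\ref{c:period}), (\ref{c:axes}) and (\ref{c:depth}) of Setup~\ref{setup:marks} for small $\eps$.

On $U$ the profile is convex or concave, with nonzero second derivative at $\tau_i$. Two tangent lines of such a positive function that are positive multiples of each other must coincide, and the tangent line at $\tau_i$ touches nowhere else. This is condition (\ref{c:unique}).

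Finally, apply Lemma~\ref{lem:generic} with $F=\{\tau_1,\dots,\tau_m\}$. All four conditions survive a sufficiently small perturbation that vanishes on a fixed neighborhood of $F$.
\end{proof}

\section{Obstructing pseudoholomorphic cylinders by toric slices}\label{sec:barrier}

The next lemma adapts the slicing argument of \cite[\S10]{MNRSTW}; compare also \cite{HS}. It holds for every compatible almost complex structure.

\begin{lemma}\label{lem:barrier}
Let $(\tau,v)$ be a confined mark of energy $E$, let $g\in\{g_+,g_-\}$, and let $J$ be $\lambda_{Y_g}$-compatible. Let $u$ be a $J$-holomorphic cylinder in $\R\times\partial Y_g$ with one positive and one negative end, and with $E(u)\leq E$. If one of its ends is at a simple orbit in $T_\tau$, then $u$ is a trivial cylinder.
\end{lemma}

\begin{proof}
Write $P=P_g=(P_1,P_2)$, $\lambda=\lambda_{Y_g}$ and $U=[b,b']$. Let the other end of $u$ be at a possibly multiply covered orbit $\gamma'$ in $T_{\tau'}$, where $\tau'\in[0,1]$. By symmetry we may assume $\tau'\leq\tau$.

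The function $f=t\circ u$ converges to $\tau$ and $\tau'$ at the two punctures. So for a regular value $s\in(0,1)\setminus\{\tau,\tau'\}$, the slice $f^{-1}(s)$ is a compact $1$-manifold. Orient it as the boundary of $\{f\leq s\}$, and let $c(s)\in H_1(T^2)=\Z^2$ be the class of its image. Then
\[
\int_{f^{-1}(s)}u^*\lambda=c(s)\cdot P(s).
\]
The class $c(s)$ changes only when $s$ crosses $\tau$ or $\tau'$, where it jumps by the signed class of the corresponding ends. Recall that the $d\lambda$-area of any part of $u$ lies in $[0,E]$.

Take $s\in(\tau,b')$. The compact surface $\{f\geq s\}$ maps to the solid torus around $T_1$, whose meridian is $(1,0)$. Hence $c(s)=(n,0)$ for some $n\in\Z$, and by Stokes' theorem this surface has area $|n|P_1(s)$. Condition (\ref{c:axes}) forces $n=0$.

Suppose that $\tau'\leq b$. Then $c=\pm v$ on $(b,\tau)$. By Stokes' theorem the area of $\{b<f<\tau\}$ is $|v\cdot P(\tau)-v\cdot P(b)|$, which contradicts condition (\ref{c:depth}). So $\tau'\in(b,\tau]$.

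Now take $s\in(b,\tau')$. The surface $\{f\leq s\}$ is compact and maps to the solid torus around $T_0$. As before, $c(s)=(0,n)$, the area is $|n|P_2(s)$, and $n=0$. Thus $c$ vanishes on both sides of $[\tau',\tau]$. Since one end is positive and the other negative, $\gamma'$ has class $v$. Condition (\ref{c:unique}) gives $\tau'=\tau$. The two ends then have the same action, so $E(u)=0$.
\end{proof}

\section{Constructing pseudoholomorphic cylinders}\label{sec:construct}

Fix $\lambda_{Y_\pm}$-compatible almost complex structures $J_\pm$. The completion of $W=Y_+\setminus\inte Y_-$ is $\C^2\setminus\{0\}$. Let $\cJ$ be the space of $\omega_0$-compatible almost complex structures on it that equal $J_+$ outside $\inte Y_+$ and $J_-$ on $Y_-\setminus\{0\}$. This space is path-connected.

Let $(\tau,v)$ be a confined mark with $v=(p,q)$, and let $T^\pm\subset\partial Y_\pm$ be the two tori over $\tau$. Choose a simple orbit $\beta^+\subset T^+$. Its radial projection $\beta^-\subset T^-$ is also an orbit. For $J\in\cJ$, let $\cM(J)$ be the space of $J$-holomorphic cylinders with a positive end at a simple orbit in $T^+$ and a negative end at a simple orbit in $T^-$, subject to the following constraint:
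\begin{itemize}
\item if $\kappa=+1$, the negative end is fixed at $\beta^-$ and the positive end is free;
\item if $\kappa=-1$, the positive end is fixed at $\beta^+$ and the negative end is free.
\end{itemize}
By Lemma~\ref{lem:indices}, in either case both ends have the same odd index
\begin{equation}\label{eq:mu}
\mu=2(p+q)+\kappa.
\end{equation}
So every $u\in\cM(J)$ has index $0$, and its energy is $E$.

\begin{proposition}\label{prop:existence}
The space $\cM(J)$ is nonempty for every $J\in\cJ$.
\end{proposition}

\begin{proof}
We show that the set of $J$ with $\cM(J)\neq\emptyset$ is nonempty, open and closed.

\medskip
\noindent\textbf{Step 1.} \emph{An invariant cylinder.}

The cone $C=\R_{>0}\cdot\beta^+$ is a symplectic surface, invariant under the circle subgroup generated by $v$. On the two ends it is a trivial cylinder, and there $J_\pm$ preserves $TC$ and its symplectic complement. Extend these two complex structures along $C\cap W$, and then extend to some $J_0\in\cJ$. The cone belongs to $\cM(J_0)$.

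\medskip
\noindent\textbf{Step 2.} \emph{Openness.}

Any $u\in\cM(J)$ is somewhere injective, because its ends are simple. Both ends have self-linking number $pq-p-q$, so $\delta(u)=0$ by \eqref{eq:adjunction}. Hence $u$ is embedded. By \eqref{eq:mu} and \ref{T1} it is regular, and it persists for nearby $J$.

\medskip
\noindent\textbf{Step 3.} \emph{Closedness.}

Let $J_n\to J$ and $u_n\in\cM(J_n)$. By condition (\ref{c:period}) and Lemma~\ref{lem:chain}, a subsequence converges to a chain of cylinders, each of energy at most $E$. The uppermost nontrivial level in $\R\times\partial Y_+$, if there were one, would have its positive end at a simple orbit in $T^+$. The lowermost nontrivial level in $\R\times\partial Y_-$ would have its negative end at a simple orbit in $T^-$. Lemma~\ref{lem:barrier} excludes both. So the limit is a single cylinder in $\C^2\setminus\{0\}$. It satisfies the same constraint as the $u_n$, and thus lies in $\cM(J)$.
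\end{proof}

\section{Asymptotic constraints after stretching the neck}\label{sec:neck}

\begin{proof}[Proof of Theorem~\ref{thm:transport}]
The hypersurface $\psi(\partial Z)$ cuts $W$ into the two cobordisms
\[
W^+=Y_+\setminus\psi(\inte Z),\qquad W^-=Z\setminus\psi^{-1}(\inte Y_-).
\]
For each mark, choose $\beta_i^\pm$ and define $\cM_i(J)$ as in \S\ref{sec:construct}. Choose a $\lambda_Z$-compatible almost complex structure satisfying \ref{T3}. Extend it, together with $J_\pm$, to almost complex structures on $\widehat{W}^\pm$ satisfying \ref{T2} for all the asymptotic constraints in use. Let $J_n\in\cJ$ be the corresponding sequence that stretches the neck along $\psi(\partial Z)$.

By Proposition~\ref{prop:existence} there are cylinders $u_{i,n}\in\cM_i(J_n)$. By Lemma~\ref{lem:chain}, a subsequence converges for each $i$ to a chain of cylinders. As in Step 3 of the previous proof, Lemma~\ref{lem:barrier} excludes levels in $\R\times\partial Y_\pm$. So the chain consists of a cylinder $u_i^+$ in $\widehat W^+$, some number $r_i\geq0$ of nontrivial cylinders in $\R\times\partial Z$, and a cylinder $u_i^-$ in $\widehat W^-$. Let $\alpha_i^\pm\subset T_i^\pm$ be the simple orbits at its two outer ends.

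\medskip
\noindent\textbf{Step 1.} \emph{There are no middle levels.}

The cylinders $u_i^\pm$ each have a simple end, so they are somewhere injective and have nonnegative index by \ref{T2}. Each middle level has index at least $1$ by \ref{T3}. By \eqref{eq:mu} the indices add up to $0$. Hence $r_i=0$ and $\ind(u_i^\pm)=0$. The two cylinders therefore meet at one orbit $\gamma_i^{d}$, with $\gamma_i$ simple and $d\geq1$, and
\[
CZ(\gamma_i^{d})=2(p_i+q_i)+\kappa_i.
\]
Since both have nonnegative energy, $A_i^-\leq\cA(\gamma_i^{d})\leq A_i^+$.

\medskip
\noindent\textbf{Step 2.} \emph{The orbit in the neck is simple.}

Let $w'$ be the writhe of the negative end of $u_i^+$, and $w''$ the writhe of the positive end of $u_i^-$. Formula \eqref{eq:adjunction} for the two cylinders gives
\begin{equation}\label{eq:sandwich}
d^2\slk(\gamma_i)+w'\ \leq\ \slk(\alpha_i^+)=p_iq_i-p_i-q_i=\slk(\alpha_i^-)\ \leq\ d^2\slk(\gamma_i)+w''.
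\end{equation}
In particular $w'\leq w''$. On the other hand $CZ(\gamma_i^d)$ is odd, so \eqref{eq:writhe} gives $w'-w''\geq d-1$. Thus $d=1$ and $w'=w''=0$. Now \eqref{eq:sandwich} says that $\slk(\gamma_i)=p_iq_i-p_i-q_i$.

\medskip
\noindent\textbf{Step 3.} \emph{Linking numbers.}

Let $i<j$ and $\gamma_i\neq\gamma_j$. The cylinders for the two marks are holomorphic for the same almost complex structures. So \eqref{eq:linking} in $\widehat W^+$ and in $\widehat W^-$ gives
\[
\lk(\alpha_i^+,\alpha_j^+)\ \geq\ \lk(\gamma_i,\gamma_j)\ \geq\ \lk(\alpha_i^-,\alpha_j^-).
\]
Since $\tau_i<\tau_j$, both outer terms equal $p_iq_j$ by Lemma~\ref{lem:indices}.
\end{proof}

\section{Toric domains in higher dimensions}\label{sec:higher}

In dimension four, linking numbers prevent us from reflecting one part of the moment curve while keeping the rest in place. With a third coordinate such a partial reflection becomes possible. A toric domain in $\C^n$ is called \emph{convex} if its moment region is convex and is preserved by decreasing coordinates within $\R^n_{\geq0}$.

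\begin{theorem}\label{thm:higher}
For every $n\geq3$ there are two smooth convex toric domains in $\C^n$ that are mapped to each other by a Hamiltonian diffeomorphism of $\C^n$, although no permutation of the coordinates relates their moment regions.
\end{theorem}

\begin{proof}
Let $b_1,b_2$ be squares of nonzero smooth functions whose supports lie in disjoint closed subintervals of $(0,\frac12)$. For small $\eps>0$ define
\[
F_\pm(x)=\sum_{j=1}^nx_j+x_3^2+\eps\left(b_1(x_3)e^{x_1-x_2}+b_2(x_3)e^{\pm(x_1-x_2)}\right),\qquad \Omega_\pm=\{x\in\R_{\geq0}^n\mid F_\pm(x)\leq1\}.
\]
Both regions lie in $[0,1]^n$, where all partial derivatives of $F_\pm$ are positive. On the support of $b=b_j$, the nonlinear part of $F_\pm$ is $x_3^2+\eps b(x_3)e^y$ with $y=\pm(x_1-x_2)$. Its Hessian in $(y,x_3)$ has nonnegative diagonal entries and determinant
\[
\eps e^y\left(b\,(2+\eps b''e^y)-\eps(b')^2e^y\right).
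\]
This is nonnegative for small $\eps$, because $(b')^2\leq Cb$. So $\Omega_\pm$ are the moment regions of smooth convex toric domains.

Let $Q(z_1,z_2)$ be a Hermitian form whose time-one flow is the unitary map $(z_1,z_2)\mapsto(z_2,z_1)$. Let $\chi$ be a smooth function that equals $0$ on the support of $b_1$ and $1$ on the support of $b_2$. The flow of the Hamiltonian $\chi(x_3)Q(z_1,z_2)$ preserves $x_1+x_2$ and $x_3,\dots,x_n$, so it is complete. Its time-one map $\Phi$ fixes $x_1,x_2$ where $\chi(x_3)=0$, and exchanges them where $\chi(x_3)=1$. Off the supports of $b_1$ and $b_2$, the functions $F_\pm$ agree and involve $x_1,x_2$ only through their sum. Hence $F_-\circ\Phi=F_+$, and $\Phi$ maps one domain onto the other.

Suppose a permutation maps $\Omega_+$ to $\Omega_-$. In both regions the intercept on the $x_3$-axis is less than $1$ and the other intercepts equal $1$, so the permutation fixes the index $3$. Consider a slice $\{x_3=\text{const}\}$ on which $b_1>0$. In both regions its unique shortest intercept is in the $x_1$-direction, so the permutation also fixes the index $1$. But on a slice with $b_2>0$, the $x_1$-intercept is the unique shortest one for $\Omega_+$ and the unique longest one for $\Omega_-$. This is a contradiction.
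\end{proof}

\begin{thebibliography}{MNRSTW}

\bibitem[AM]{AM} M. R. R. Alves and M. Meiwes, \emph{Braid stability and the Hofer metric}, Ann. H. Lebesgue \textbf{7} (2024).

\bibitem[Bo]{Bo} F. Bourgeois, \emph{A Morse--Bott approach to contact homology}, Ph.D. thesis, Stanford University, 2002.

\bibitem[BEHWZ]{BEHWZ} F. Bourgeois, Y. Eliashberg, H. Hofer, K. Wysocki and E. Zehnder, \emph{Compactness results in symplectic field theory}, Geom. Topol. \textbf{7} (2003), 799--888.

\bibitem[Br]{Br} J. Brendel, \emph{Hamiltonian classification of toric fibres and symmetric probes}, Algebr. Geom. Topol. \textbf{25} (2025).

\bibitem[Ch]{Ch} Yu. V. Chekanov, \emph{Lagrangian tori in a symplectic vector space and global symplectomorphisms}, Math. Z. \textbf{223} (1996), 547--559.

\bibitem[CCFHR]{CCFHR} K. Choi, D. Cristofaro-Gardiner, D. Frenkel, M. Hutchings and V. G. B. Ramos, \emph{Symplectic embeddings into four-dimensional concave toric domains}, J. Topol. \textbf{7} (2014), 1054--1076.

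\bibitem[Ci]{Ci} K. Cieliebak, \emph{Symplectic boundaries: creating and destroying closed characteristics}, Geom. Funct. Anal. \textbf{7} (1997), 269--321.

\bibitem[CFHW]{CFHW} K. Cieliebak, A. Floer, H. Hofer and K. Wysocki, \emph{Applications of symplectic homology II: Stability of the action spectrum}, Math. Z. \textbf{223} (1996), 27--45.

\bibitem[Dr]{Dr} D. L. Dragnev, \emph{Fredholm theory and transversality for noncompact pseudoholomorphic maps in symplectizations}, Comm. Pure Appl. Math. \textbf{57} (2004), 726--763.

\bibitem[EH]{EH} Y. Eliashberg and H. Hofer, \emph{Unseen symplectic boundary}, in: Manifolds and geometry (Pisa, 1993), Cambridge Univ. Press, 1996, 178--189.

\bibitem[FHW]{FHW} A. Floer, H. Hofer and K. Wysocki, \emph{Applications of symplectic homology I}, Math. Z. \textbf{217} (1994), 577--606.

\bibitem[Gr]{Gr} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985), 307--347.

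\bibitem[HMS]{HMS} U. Hryniewicz, A. Momin and P. A. S. Salom\~ao, \emph{A Poincar\'e--Birkhoff theorem for tight Reeb flows on $S^3$}, Invent. Math. \textbf{199} (2015), 333--422.

\bibitem[Hu1]{Hlect} M. Hutchings, \emph{Lecture notes on embedded contact homology}, in: Contact and symplectic topology, Bolyai Soc. Math. Stud. \textbf{26}, Springer, 2014, 389--484.

\bibitem[Hu2]{Hzeta} M. Hutchings, \emph{Zeta functions of dynamically tame Liouville domains}, arXiv:2402.07003.

\bibitem[Hu3]{Hclass} M. Hutchings, \emph{Classification of some open toric domains}, preprint (title and scope quoted from memory).

\bibitem[HN]{HN} M. Hutchings and J. Nelson, \emph{Cylindrical contact homology for dynamically convex contact forms in three dimensions}, J. Symplectic Geom. \textbf{14} (2016), 983--1012.

\bibitem[HS]{HS} M. Hutchings and M. Sullivan, \emph{Rounding corners of polygons and the embedded contact homology of $T^3$}, Geom. Topol. \textbf{10} (2006), 169--266.

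\bibitem[MNRSTW]{MNRSTW} A. Marinkovi\'c, J. Nelson, A. Rechtman, L. Starkston, S. Tanny and L. Wang, \emph{Properties of contact toric structures and concave boundaries of linear plumbings}, arXiv:2501.08451.

\bibitem[Si]{Si} R. Siefring, \emph{Relative asymptotic behavior of pseudoholomorphic half-cylinders}, Comm. Pure Appl. Math. \textbf{61} (2008), 1631--1684.

\bibitem[We1]{We} C. Wendl, \emph{Automatic transversality and orbifolds of punctured holomorphic curves in dimension four}, Comment. Math. Helv. \textbf{85} (2010), 347--407.

\bibitem[We2]{Wlect} C. Wendl, \emph{Lectures on symplectic field theory}, arXiv:1612.01009.

\end{thebibliography}

\end{document}
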